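# Quantile Graphical Models under Total Positivity: Optimal Rates without Smoothness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to logarithmic factors, how fast totally positive (MTP₂, or affiliated) distributions and their conditional quantiles can be estimated. For $D$-way tables with $m$ levels per coordinate, the minimax risk in total variation is $\min\{1,(m/n)^{2/(D+3)},(m^D/n)^{1/2}\}$. For a $d$-dimensional vector whose conditional independence graph has degree at most $s$, the minimax risk for its conditional quantile processes is $n^{-2/(s+5)}+\sqrt{\log d/n}$. Neither result requires smoothness, density bounds, moments or eigenvalue conditions, and the estimators run in polynomial time for fixed $D$ and $s$. We also find the total variation rate for Hölder MTP₂ densities in every dimension, and the cost of the dimension $d$ in graph recovery. The proofs rest on a structure theorem: every MTP₂ table is within about $k^{-2}$ of a model with $O(mk^{D-1})$ parameters, whose form can be read from the bivariate marginals.

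## 1. Introduction

Networks of conditional dependence are used to study bidding in auctions and to trace spillovers between financial institutions. In both settings the data are far from Gaussian. Belloni, Chen and Chernozhukov [5] proposed to read such a network from conditional quantile functions, joining $a$ and $b$ when some quantile of $X_a$ given the other variables moves with $X_b$. Their theory, like that of [4], starts from a series specification of these functions and adds conditions on densities and design matrices. They point out that mutually coherent specifications can be hard to find. Some restriction is unavoidable: over all absolutely continuous laws, no valid test of conditional independence has power above its level [18].

We ask what can be achieved under one qualitative restriction on the joint law. A density or mass function $p$ is *multivariate totally positive of order two* (MTP₂) if
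$$p(x)\,p(x')\le p(x\wedge x')\,p(x\vee x')\quad\text{for all }x,x'. \tag{1}$$
Economists know this property as affiliation [16]. It survives increasing transformations of the coordinates, allows interactions of every order, and does not require continuity. It is too weak for maximum likelihood, since the likelihood is unbounded over MTP₂ densities [17]. To our knowledge, nonparametric minimax rates under (1) were known only in dimension two. There Hütter, Mao, Rigollet and Robeva [11] obtained them in Hellinger loss, under upper and lower bounds on the density.

We obtain rates in every dimension. Up to powers of $\log n$, the findings are as follows.

1. Learning an MTP₂ table on $[m]^D$ to total variation error $\epsilon$ takes $\min\{m\epsilon^{-(D+3)/2},\,m^D\epsilon^{-2}\}$ observations. For fixed accuracy, the cost is linear in the number of levels.
2. If the graph has degree at most $s$, the minimax rate for all conditional quantile processes is $n^{-2/(s+5)}+\sqrt{\log d/n}$. The first term is the classical rate for a twice differentiable function of $s+1$ variables, although no derivative is assumed.
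3. For $\beta$-Hölder MTP₂ densities on $[0,1]^D$ that are bounded away from zero, with $0<\beta\le2$, the minimax rate is $n^{-\beta/(2\beta+1)}+n^{-2/(D+4)}$.
4. All edges of strength $\theta$ can be found, with no false edges, from $\theta^{-2}\log d+\theta^{-(s+5)/2}$ observations. The first term is necessary, and so is a second term with exponent linear in $s$.

The main idea is to describe a point by the binary digits of its coordinates. Under (1), conditioning can only reduce the average covariance of two digits. Their interaction in the full table is therefore bounded by a quantity computed from a bivariate marginal. In a bivariate table, strong interactions draw on a common budget of log odds ratio, which forces them to form a sparse graph. The digits can then be generated in an order in which each depends on few of its predecessors.

Several ingredients come from earlier work. The covariance decomposition behind Lemma 1 underlies the results of Fallat et al. [8] on Markov properties of MTP₂ laws. The counting argument is in the spirit of the block decompositions of Marcus and Tardos [15]. The selection step adapts minimum distance estimation [7], and the passage from distribution functions to quantiles is the rearrangement of [6]. Graph estimation for Gaussian MTP₂ laws is studied in [13, 20]. Hore et al. [10] test conditional independence under stochastic monotonicity.

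Section 2 gives examples and Section 3 sets up the models. Section 4 defines the estimators, and Section 5 states the results. The appendices contain the proofs.

**Notation.** We write $[m]=\{1,\dots,m\}$ and $V=[d]$. The vectors $X_{-a}$ and $X_{-ab}$ omit the indicated coordinates. The operations $\wedge,\vee$ act coordinatewise, and "increasing" is meant weakly. A *box* is a product of intervals, and a *grid* is a product of finite partitions of the axes into intervals. Total variation distance is $\mathrm{TV}$, and $0/0=0$. The symbols $\mathbb P_n$ and $\mathbb E_n$ denote empirical probabilities and means over the part of the sample in use. Constants in $\lesssim$ and $\asymp$ may depend on $D$, $s$, $\beta$ and $R$ only.

## 2. Motivating Examples

### 2.1. Affiliated Values

Affiliation of the bidders' signals is the standard assumption in auction theory [16]. Increasing bid functions pass it on to the bids. The law of one bid given the others is then a natural object to estimate, and economic theory supplies neither a functional form nor smoothness constants for it.

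### 2.2. Systemic Risk

The CoVaR of [1] and its network version in [5] are conditional quantiles of one return given others. Total positivity has been proposed as a restriction on returns in [2]. It covers Gaussian copulas with nonnegative partial correlations. It also covers every density
$$p(x)\propto\exp\Big\{-\sum_a\phi_a(x_a)-\sum_{a,b}\psi_{ab}(x_a-x_b)+\sum_{A\subseteq V}c_A\min_{a\in A}x_a\Big\}$$
with $\phi_a$ measurable, $\psi_{ab}$ convex and $c_A\ge0$. The conditional quantiles of such laws are in general neither linear nor additive.

## 3. Quantile Graphical Models under Total Positivity

### 3.1. Conditional Independence Graphs

We call a law on $\mathbb R^d$ MTP₂ if its cell probabilities on every grid satisfy (1). This includes laws with an MTP₂ density (see Appendix B), and also singular laws.

The conditional independence graph has edge set $E^I$, where $\{a,b\}\notin E^I$ if and only if $X_a\perp X_b\mid X_{-ab}$. Let $N(a)$ be the set of neighbors of $a$.

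**Condition TP.** *The observations are $n$ i.i.d. copies of $X_V$, and:*

*(i) the law of $X_V$ is MTP₂, with continuous marginal distribution functions $F_a$;*

*(ii) for every $a$, $|N(a)|\le s$, and the law of $X_a$ given $X_{-a}$ depends only on $X_{N(a)}$.*

Let $\mathcal P_{d,s}$ be the class of such laws. The last part of (ii) is the local Markov property, which is automatic for positive densities [14].

Let $F_a(y\mid\cdot)$ and $Q_a(\tau\mid\cdot)$ denote conditional distribution and quantile functions of $X_a$. Since no moments are assumed, we measure errors on the scale of ranks:
$$\mathcal L_a(\hat Q_a)=\mathrm E_X\int_0^1\big|F_a(\hat Q_a(\tau\mid X_{-a}))-F_a(Q_a(\tau\mid X_{-a}))\big|\,d\tau ,$$
where $X$ is a fresh draw. The *strength* $\theta_{ab}$ is the loss incurred by using $Q_a(\tau\mid X_{-ab})$ in place of $Q_a(\tau\mid X_{-a})$. By Fubini's theorem,
$$\theta_{ab}=\int\theta_{ab}(y)\,dF_a(y),\qquad \theta_{ab}(y)=\mathrm E\big|F_a(y\mid X_{-a})-F_a(y\mid X_{-ab})\big|. \tag{2}$$
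We have $|\theta_{ab}(y)-\theta_{ab}(y')|\le2|F_a(y)-F_a(y')|$. Hence $\theta_{ab}>0$ exactly when $\{a,b\}\in E^I$.

### 3.2. Bisection Models

A *table* is a mass function $p$ on $[m]^D$, with associated law $\mathrm P$. Adding empty levels if needed, we take $m=2^L$ with $L\ge1$.

A *split* is a dyadic interval $I$ with at least two points on one of the $D$ axes. Its lower and upper halves are $I^-$ and $I^+$, and its *depth* is $\log_2(m/|I|)$. The same letter denotes the event that the relevant coordinate lies in $I$. Inclusion between splits always refers to the same axis. There are fewer than $Dm$ splits, and every point lies in $DL$ of them.

For splits on different axes, define
$$w_{IJ}=\mathrm P(I\cap J)\,\mathrm{Cov}(1_{I^+},1_{J^+}\mid I\cap J)=\mathrm P(I^+\cap J^+)-\frac{\mathrm P(I^+\cap J)\,\mathrm P(I\cap J^+)}{\mathrm P(I\cap J)}. \tag{3}$$
For an MTP₂ table, $0\le w_{IJ}\le \mathrm P(I\cap J)$. A *pair* will always mean an unordered pair of splits on different axes.

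A *link graph* $\Gamma$ is a set of pairs such that $\{I,J\}\in\Gamma$, $I\subseteq I'$ and $J\subseteq J'$ imply $\{I',J'\}\in\Gamma$. Its omitted weight is
$$W(\Gamma)=\sum_{\{I,J\}\notin\Gamma}w_{IJ}.$$
An ordering of the splits is *admissible* if each split precedes those it strictly contains. Its *width* is the largest number of earlier splits linked to any one split.

Fix a link graph and an admissible ordering. Let $\mathcal H_I$ be the partition of the event $I$ obtained by halving, in order, the earlier splits linked to $I$. Numbers $\pi_{I,H}\in[0,1]$, for $H\in\mathcal H_I$, define a random point as follows. Start from the box $[m]^D$ and run through the splits. If the current box lies in $I$, then it lies in a single $H\in\mathcal H_I$. Keep its part in $I^+$ with probability $\pi_{I,H}$, and otherwise keep its part in $I^-$.

We call the law of the final point a *bisection model*. It has $M=\sum_I|\mathcal H_I|$ parameters. Width at most $k$ gives $M\le Dm(k+1)^{D-1}$.

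## 4. Estimators for High-Dimensional Quantile Graphical Models

### 4.1. Estimator for Tables

The link graph is chosen by a linear program.

**Algorithm 4.1** (Table Estimator). Let $k=\lceil(n/m)^{1/(D+3)}\rceil$, and divide the sample into two halves.

*Step 1.* Compute the empirical version $\hat w_{IJ}$ of (3) from the first half. Maximize $\sum_{\{I,J\}}\hat w_{IJ}\gamma_{IJ}$ over $\alpha_{IJ},\alpha_{JI}\ge0$, subject to
$$\gamma_{IJ}=\alpha_{IJ}+\alpha_{JI}\le1,\qquad \sum_J\alpha_{IJ}\le k\ \text{ for all }I,\qquad \gamma_{IJ}\le\gamma_{I'J'}\ \text{ if }I\subseteq I',\ J\subseteq J'.$$

*Step 2.* Given a solution $\hat\gamma$, set $\hat\Gamma=\{\{I,J\}:\hat\gamma_{IJ}\ge1/2\}$. Compute an admissible ordering of width at most $4k$ as in Lemma 4.

*Step 3.* Return the bisection model with $\pi_{I,H}=\mathbb P_n(H\cap I^+)/\mathbb P_n(H)$, computed from the second half.

### 4.2. Estimators for Quantiles and Graphs

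For each threshold, we estimate the laws of the regressors below and above it, and then apply Bayes' rule.

**Algorithm 4.2** (Quantile Graph Estimator). Let $m$ be the smallest power of two that is at least $n^{2/(s+5)}$. Use three disjoint subsamples of size $n'=\lfloor n/3\rfloor$.

*Step 1.* From the first subsample, compute the empirical $l/m$-quantiles $\xi_{al}$ of $X_a$, for $a\in V$ and $l\in[m-1]$. Let $\bar X_a\in[m]$ index the resulting interval containing $X_a$. Put $Y_{al}=1\{X_a\le\xi_{al}\}$.

*Step 2.* Use the second subsample for each $a$, $l$ and $S\subseteq V\setminus\{a\}$ with $|S|\le s$. For $y=0,1$, apply Algorithm 4.1 to the $n_y$ values of $\bar X_S$ with $Y_{al}=y$. Call the result $\hat p_y$; use any table if $n_y\le1$, and $\hat p_y=1$ if $S=\emptyset$. Set
$$\hat f_{alS}(x)=\frac{n_1\hat p_1(\bar x_S)}{n_0\hat p_0(\bar x_S)+n_1\hat p_1(\bar x_S)}.$$

*Step 3.* From the third subsample, compute
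$$\hat T_{al}(S)=\max_{S'}\big|\mathbb E_n[(Y_{al}-\hat f_{alS})\,\mathrm{sign}(\hat f_{alS'}-\hat f_{alS})]\big|.$$
Let $\hat f_{al}=\hat f_{alS}$ for a minimizer $S$ of $\hat T_{al}$.

*Step 4.* Set $\hat Q_a(\tau\mid x)=\xi_{a\hat l}$, where $\hat l=1\vee\#\{l:\hat f_{al}(x)<\tau\}$. Given a critical value $\overline{\mathrm{cv}}$, set
$$\hat\theta_{ab}=\max_l\min_{S\not\ni b}\hat T_{al}(S),\qquad \hat E^I=\{\{a,b\}:\hat\theta_{ab}\vee\hat\theta_{ba}>\overline{\mathrm{cv}}\}.$$

**Comment 4.1** (Computation). For fixed $D$, Algorithm 4.1 takes time polynomial in $m$ and $n$. For fixed $s$, Algorithm 4.2 takes $d^{2s+1}$ times a polynomial in $n$.

## 5. Main Theoretical Results

### 5.1. Totally Positive Distributions

**Theorem 1** (Structure of MTP₂ Tables). *Let $p$ be an MTP₂ table on $[m]^D$, with $m=2^L$, and let $k\ge1$ be an integer. There are a link graph $\Gamma$ and an admissible ordering of width at most $k$ such that*
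$$W(\Gamma)\le C D^4k^{-2}\log^5(mk),$$
*where $C$ is absolute. Both depend only on the bivariate marginals of $p$. The table $p$ is within total variation $2W(\Gamma)$ of a bisection model with at most $Dm(k+1)^{D-1}$ parameters.*

Cell probabilities may be zero or arbitrarily unequal. The next theorem converts this approximation into a rate and shows that the exponents are optimal.

**Theorem 2** (Minimax Rate for Tables). *Fix $D\ge1$. For $m,n\ge2$, put*
$$\epsilon_n=\min\{1,\ (m/n)^{2/(D+3)},\ (m^D/n)^{1/2}\}.$$
*With the supremum taken over all MTP₂ tables on $[m]^D$,*
$$\epsilon_n\lesssim\inf_{\hat p}\sup_p\mathrm E\,\mathrm{TV}(\hat p,p)\lesssim\epsilon_n\log^5n .$$
*Moreover, for every $u>0$, with probability at least $1-2e^{-u}$ the output of Algorithm 4.1 satisfies*
$$\mathrm{TV}(\hat p,p)\lesssim(m/n)^{2/(D+3)}\log^5n+\sqrt{u/n}\,\log^2n. \tag{4}$$

For $0<\beta\le2$, let $\mathcal D(\beta,R)$ be the class of MTP₂ densities on $[0,1]^D$ with $R^{-1}\le p\le R$ and $\beta$-Hölder norm at most $R$.

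**Theorem 3** (Minimax Rate for Hölder Densities). *Fix $D\ge2$, $0<\beta\le2$ and a sufficiently large $R$. For $n\ge2$, put $\epsilon_n'=n^{-\beta/(2\beta+1)}+n^{-2/(D+4)}$. Then*
$$\epsilon_n'\lesssim\inf_{\hat p}\sup_{p\in\mathcal D(\beta,R)}\mathrm E\,\mathrm{TV}(\hat p,p)\lesssim\epsilon_n'\log n .$$

Without (1), the rate is $n^{-\beta/(2\beta+D)}$. Total positivity therefore gives a polynomial improvement for every $\beta<2$ and every $D\ge2$. For $D=2$, this phenomenon was found in [11].

### 5.2. Conditional Quantiles and Graphs

Define
$$r_n=n^{-2/(s+5)}+\sqrt{\frac{\log d}{n}},\qquad \bar r_n=n^{-2/(s+5)}\log^5n+\sqrt{\frac{\log d}{n}}\,\log^2n .$$

**Theorem 4** (Minimax Rate for Conditional Quantile Processes). *Fix $s\ge1$. For all $d\ge s+1$ and $n\ge6$,*
$$1\wedge r_n\lesssim\inf_{\hat Q}\sup_{\mathrm P\in\mathcal P_{d,s}}\mathrm E\max_{a\in V}\mathcal L_a(\hat Q_a)\lesssim\bar r_n .$$
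*Algorithm 4.2 attains the upper bound.*

For $s=1$ the first term is the isotonic rate $n^{-1/3}$. For $s\ge2$, monotonicity of the conditional quantiles alone gives no uniform rate, because the regressors may lie on an antichain. Theorem 4 uses total positivity of the response and the regressors together.

**Corollary 1** (Graph Recovery). *Fix $s\ge1$, and let $d\ge s+1$. There are constants $C_s,c_s>0$ with the following properties.*

*(i) Let $n\ge6$ and $\overline{\mathrm{cv}}=C_s\bar r_n$. For every $\mathrm P\in\mathcal P_{d,s}$ and $\theta>4\overline{\mathrm{cv}}$, with probability at least $1-1/n$,*
$$\{\{a,b\}:\theta_{ab}\ge\theta\}\subseteq\hat E^I\subseteq E^I. \tag{5}$$

*(ii) Let $0<\theta\le c_s$. If some procedure achieves (5) with probability at least $3/4$ for every $\mathrm P\in\mathcal P_{d,s}$, then $n\gtrsim\theta^{-2}\log d+\theta^{-s/8}$.*

Thus the dimension costs $\theta^{-2}\log d$ observations up to powers of $\log n$, as in a parametric model. The nonparametric cost is added to this term. Control of false edges needs no lower bound on the strength of the true ones.

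**Comment 5.1** (Scope). We do not determine the logarithmic factors, or the exact exponent of the second term in graph recovery, which lies between $s/8$ and $(s+5)/2$. All losses here are of $L^1$ type. The constant in $\overline{\mathrm{cv}}$ comes from the proof and is not calibrated for practice. Condition TP and the conditions of [5] are not nested: the latter allow negative dependence and deliver root-$n$ inference on coefficients.

## Appendix A. Proofs of Section 5

This appendix proves the upper bounds, using the lemmas of Appendix B. The lower bounds are proved in Appendix C.

### Proof of Theorem 1

Let $t=\lfloor k/(12DL)\rfloor$. If $t=0$, take $\Gamma=\emptyset$. Then $W(\Gamma)\le D^2L^2\le144D^4L^4/k^2$. Assume from now on that $t\ge1$, so that $t\ge k/(24DL)$.

*Step 1. (The graph.)* Put $\eta=(mk)^{-2}$ and $\delta=2t^{-2}\log(1/\eta)$. Call a pair $\{I,J\}$ *strong* if
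$$\mathrm P(I\cap J)\ge\eta\quad\text{and}\quad w_{IJ}\ge\delta\,\mathrm P(I\cap J).$$
Link $I$ and $J$ if there is a strong pair $\{I',J'\}$ with $I'\subseteq I$ and $J'\subseteq J$. This defines a link graph $\Gamma$, and every link has $\mathrm P(I\cap J)\ge\eta$.

Two given axes carry fewer than $m^2$ pairs, and their probabilities $\mathrm P(I\cap J)$ sum to $L^2$. No omitted pair is strong, so
$$W(\Gamma)\le D^2(L^2\delta+m^2\eta)\le CD^4k^{-2}\log^5(mk).$$

*Step 2. (Links between two discordant links.)* Fix two axes and a depth on each. Suppose that $\{I_1,J_2\}$ and $\{I_2,J_1\}$ are links at these depths, with $I_1<I_2$ and $J_1<J_2$. We claim that at most $t^2$ links $\{I,J\}$ at these depths satisfy $I_1<I<I_2$ and $J_1<J<J_2$.

Form a two-way array from the bivariate marginal. Its rows are $I_1$, the single levels between $I_1$ and $I_2$, and $I_2$. Its columns are formed in the same way from $J_1$ and $J_2$. The array satisfies (1), and its two off-diagonal corners are at least $\eta$.

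The rectangles $I\times J$ in question are disjoint. Each contains the rectangle of a strong pair, whose conditional covariance is at least $\delta$. By Lemma 3, their number is at most $\delta^{-1}\log(1/\eta^2)=t^2$.

*Step 3. (Counting.)* With the same axes and depths, select any $r$ splits on the first axis and any $r'$ on the second. Record their links in an $r\times r'$ zero–one matrix, with rows and columns in increasing order. Cut the matrix into $t\times t$ tiles, allowing smaller tiles at the border. The tiles form at most $(r+r')/t+1$ antidiagonals.

On each antidiagonal, the first and last nonzero tiles contain at most $t^2$ links each. If they are distinct, choose one link from each. Every tile between them lies strictly between these two links in both coordinates. By Step 2, those tiles contain at most $t^2$ links in total.

Each antidiagonal therefore contains at most $3t^2$ links. If $r+r'\ge t$, the matrix contains at most $6t(r+r')$ links. If $r+r'<t$, the same bound follows from $rr'\le t(r+r')$.

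*Step 4. (Ordering.)* Let $U$ be any set of splits. Partition it into $DL$ classes by axis and depth, and apply Step 3 to every two classes on different axes. This shows that $U$ spans at most $6tDL|U|\le k|U|/2$ links. Lemma 4 gives an admissible ordering of width at most $k$.

The construction uses only bivariate marginals. The last assertion of the theorem is Lemma 5 with $\pi_{I,H}=\mathrm P(I^+\mid H)$. ∎

### Proof of Theorem 2, upper bounds

Padding changes $m$ by a factor of at most two. The bound (4) is trivial if $m>n$, so let $m\le n$.

The monotonicity constraints make $\hat\Gamma$ a link graph. Any set $U$ of splits spans at most $2\sum_{I\in U}\sum_J\hat\alpha_{IJ}\le2k|U|$ of its links. Hence Lemma 4 provides the ordering required in Step 2 of the algorithm, and $M\lesssim mk^{D-1}$.

Let $\Delta$ be the largest sum of $|\hat w_{IJ}-w_{IJ}|$ over a set of at most $kDm$ pairs. Every feasible $\gamma$ has entries in $[0,1]$ with sum at most $kDm$. Hence $|\sum(\hat w_{IJ}-w_{IJ})\gamma_{IJ}|\le\Delta$.

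The indicator of the graph $\Gamma$ from Theorem 1 is feasible: set $\alpha_{IJ}=1$ when $J$ is linked to $I$ and precedes it, and $\alpha_{IJ}=0$ otherwise. Since $w_{IJ}\ge0$, optimality of $\hat\gamma$ gives
$$W(\hat\Gamma)\le2\sum w_{IJ}(1-\hat\gamma_{IJ})\le2W(\Gamma)+4\Delta. \tag{6}$$

It remains to bound $\Delta$, which is zero when $D=1$. On the convex cone $\{0\le x,y\le z\}$, all partial derivatives of $xy/z$ are bounded by one in absolute value. By (3), $|\hat w_{IJ}-w_{IJ}|$ is therefore at most a sum of four terms $|\mathbb P_n(A)-\mathrm P(A)|$, each with $A\subseteq I\cap J$. It follows that $\mathrm E(\hat w_{IJ}-w_{IJ})^2\lesssim\mathrm P(I\cap J)/n$. By Cauchy–Schwarz,
$$\mathrm E\Delta\le\Big(kDm\sum\mathrm E(\hat w_{IJ}-w_{IJ})^2\Big)^{1/2}\lesssim L\sqrt{km/n}.$$
Changing one observation changes $\Delta$ by $O(D^2L^2/n)$. McDiarmid's inequality then gives $\Delta\lesssim L\sqrt{km/n}+L^2\sqrt{u/n}$ with probability at least $1-e^{-u}$.

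Apply Lemma 5 conditionally on the first half of the sample, and use (6). With probability at least $1-2e^{-u}$,
$$\mathrm{TV}(\hat p,p)\lesssim k^{-2}\log^5(mk)+L\sqrt{mk^{D-1}/n}+L^2\sqrt{u/n}.$$
Since $k\asymp(n/m)^{1/(D+3)}$, this is (4). Integrating over $u$ bounds the risk by a multiple of $(m/n)^{2/(D+3)}\log^5n$. The empirical table has risk at most $\sqrt{m^D/n}$, and every table has risk at most one. ∎

### Proof of Theorem 3, upper bound

Put $\beta'=\beta\wedge1$. Discretize on a regular grid with $m=2^L\asymp n^{1/(2\beta'+1)}$ intervals per axis. Replacing $p$ by its cell averages costs $O(m^{-\beta'})$ in total variation.

Choose an integer $\kappa\ge1$ with $2^\kappa\asymp n^{2/(D+4)}$. Link splits of depths $\ell,\ell'$ on different axes when $\ell+\ell'\le\kappa$, and order the splits by depth.

Fix two axes and two depths. We have $\mathrm P(I\cap J)\le R2^{-\ell-\ell'}$. By Lemma 3, applied to the whole bivariate table, the conditional covariances in (3) sum to at most $4\log R$. Summing over $\ell+\ell'>\kappa$ gives $W(\Gamma)\lesssim\kappa2^{-\kappa}$.

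A split of depth $\ell>\kappa$ has $|\mathcal H_I|=1$. For $\ell\le\kappa$, we have $|\mathcal H_I|\lesssim2^{(D-1)\min(\ell,\kappa-\ell)}$, and
$$\ell+(D-1)\min(\ell,\kappa-\ell)\le D\kappa/2.$$
Hence $M\lesssim m+\kappa2^{D\kappa/2}$. Fit the bisection model by empirical frequencies, and spread its mass uniformly within cells. By Lemma 5, the risk is at most a multiple of
$$m^{-\beta'}+\kappa2^{-\kappa}+\sqrt{LM/n}\lesssim\big(n^{-\beta'/(2\beta'+1)}+n^{-2/(D+4)}\big)\log n.$$
For $\beta>1$, the first term on the right is $n^{-1/3}\le n^{-2/(D+4)}$. The claim follows for all $\beta\le2$. ∎

### Proof of Theorem 4, upper bound

Write $f_{al}=F_a(\xi_{al}\mid X_{-a})$, and let $\|\cdot\|$ be the $L^1(\mathrm P)$ norm with the sample held fixed. In each of Steps 1–3, constants are chosen so that the failure probability is at most $1/(3n)$.

*Step 1. (The grid.)* By the Dvoretzky–Kiefer–Wolfowitz inequality,
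$$\max_{a,l}|F_a(\xi_{al})-l/m|\le\zeta,\qquad\text{where }\zeta\asymp\sqrt{\log(dn)/n}.$$
Condition on such a first subsample. Every interval of the grid has probability at most $1/m+2\zeta$. Condition TP(ii) and Lemma 2 give
$$\big\|f_{al}-\mathrm E[Y_{al}\mid\bar X_{N(a)}]\big\|\le s(1/m+2\zeta)\lesssim\bar r_n .$$

*Step 2. (The correct neighborhood.)* Take $S=N(a)$. Given the labels $Y_{al}$, the group with label $y$ is an i.i.d. sample from the law $p_y$ of $\bar X_S$ given $Y_{al}=y$. This table is MTP₂, because it is a marginal of the law conditioned on a box.

By (8) below, $\|\hat f_{alS}-\mathrm E[Y_{al}\mid\bar X_S]\|$ is at most
$$\sum_{y=0,1}\Big\{2\frac{n_y}{n'}\mathrm{TV}(\hat p_y,p_y)+\Big|\frac{n_y}{n'}-\mathrm P(Y_{al}=y)\Big|\Big\}.$$
Apply (4) with $u\asymp\log(dn)$ to the first term, and Hoeffding's inequality to the second. If $n_y\le1$, the first term is $O(1/n)$. We use that $(n_y/n')\,n_y^{-c}\le(n')^{-c}$ for $0\le c\le1$, and that $(m/n)^{2/(s+3)}\asymp n^{-2/(s+5)}$. A union bound over $a$ and $l$, together with Step 1, gives
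$$e_n:=\max_{a,l}\|\hat f_{alN(a)}-f_{al}\|\lesssim\bar r_n .$$

*Step 3. (Selection.)* Condition also on the second subsample. The population version of $\hat T_{al}(S)$ is
$$T_{al}(S)=\max_{S'}\big|\mathrm E[(f_{al}-\hat f_{alS})\,\mathrm{sign}(\hat f_{alS'}-\hat f_{alS})]\big|.$$
It is at most $\|f_{al}-\hat f_{alS}\|$. Taking $S'=N(a)$ shows that it is at least $\|f_{al}-\hat f_{alS}\|-2e_n$.

Apply Hoeffding's inequality to the at most $md^{2s+1}$ averages involved. We obtain a deterministic $\rho\asymp\bar r_n$ such that, for all $a,l,S$,
$$\big|\hat T_{al}(S)-\|\hat f_{alS}-f_{al}\|\big|\le\rho,\qquad e_n\le\rho,\qquad 1/m+\zeta\le\rho. \tag{7}$$
In particular, $\|\hat f_{al}-f_{al}\|\le3\rho$.

*Step 4. (Quantiles.)* Let $l^*=\#\{l:f_{al}(x)<\tau\}$. Then $\xi_{al^*}<Q_a(\tau\mid x)\le\xi_{a,l^*+1}$, where $\xi_{a0}=-\infty$ and $\xi_{am}=\infty$. Hence
$$|F_a(\hat Q_a)-F_a(Q_a)|\le\frac1m\sum_l\big|1\{\hat f_{al}(x)<\tau\}-1\{f_{al}(x)<\tau\}\big|+\frac2m+2\zeta .$$
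Integrating over $\tau$ and $x$ gives $\max_a\mathcal L_a(\hat Q_a)\le5\rho$. This holds with probability at least $1-1/n$, and the loss never exceeds one. ∎

### Proof of Corollary 1(i)

Take $\overline{\mathrm{cv}}=2\rho$, and work on the event (7). If $\{a,b\}\notin E^I$, the choice $S=N(a)$ gives $\hat\theta_{ab}\le2\rho$. Likewise $\hat\theta_{ba}\le2\rho$.

If $b\notin S$, then $\hat f_{alS}$ is a function of $X_{-ab}$. Conditional expectation is an $L^1$ contraction, so $\theta_{ab}(\xi_{al})\le2\|f_{al}-\hat f_{alS}\|$. The Lipschitz property after (2) gives $\theta_{ab}\le\max_l\theta_{ab}(\xi_{al})+2\rho$. Therefore $\hat\theta_{ab}\ge\theta_{ab}/2-2\rho$, which exceeds $2\rho$ whenever $\theta_{ab}>8\rho$. ∎

## Appendix B. Technical Lemmas for Totally Positive Laws

We use three classical facts.

**(F1)** *Four functions theorem* [3, 12]. Suppose that nonnegative measurable functions on a finite product of real chains satisfy $g_1(x)g_2(x')\le g_3(x\wedge x')g_4(x\vee x')$ for all $x,x'$. Then $\int g_1\int g_2\le\int g_3\int g_4$ for every $\sigma$-finite product measure. In particular, an MTP₂ density gives an MTP₂ table on every grid. Also, MTP₂ tables remain so after merging adjacent levels, taking marginals, or conditioning on a box.

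**(F2)** *FKG inequality* [9]. Under an MTP₂ table, two functions that are increasing on its support have nonnegative covariance.

**(F3)** *Local criterion* [12]. A positive table is MTP₂ if and only if all its adjacent $2\times2$ log odds ratios, with the other coordinates fixed, are nonnegative.

We also use an elementary inequality. If $p_0,p_1,q_0,q_1\ge0$ and $f=q_1/(q_0+q_1)$, then
$$|p_1-f(p_0+p_1)|=|(1-f)(p_1-q_1)-f(p_0-q_0)|\le|p_1-q_1|+|p_0-q_0|. \tag{8}$$

**Lemma 1** (Refining a Grid). *Let $\mathrm P$ be an MTP₂ table and $\phi$ an increasing function. Let the grid $\mathcal G'$ arise from a grid $\mathcal G$ by cutting one interval $J$ of one axis into $J^-<J^+$. Then*
$$\mathrm E\big|\mathrm E[\phi\mid\mathcal G']-\mathrm E[\phi\mid\mathcal G]\big|\le2\,\mathrm P(J)\,\mathrm{Cov}(\phi,1_{J^+}\mid J).$$
*Moreover, $\mathrm E[\phi\mid\mathcal G]$ is increasing over the cells of positive probability.*

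*Proof.* We may assume $\phi\ge0$. For cells $A\le A'$, apply (F1) with
$$g_1=\phi p1_A,\quad g_2=p1_{A'},\quad g_3=p1_A,\quad g_4=\phi p1_{A'}.$$
This gives $\mathrm E[\phi\mid A]\le\mathrm E[\phi\mid A']$, which is the second claim.

For a binary variable $Y$, we have $\mathrm E|\mathrm E[\phi\mid Y]-\mathrm E\phi|=2|\mathrm{Cov}(\phi,Y)|$. Apply this within each cell of $\mathcal G$, with $Y=1_{J^+}$. The covariances are nonnegative by (F2). So the left side of the first claim equals
$$2\,\mathrm P(J)\,\mathrm E[\mathrm{Cov}(\phi,1_{J^+}\mid\mathcal G)\mid J].$$
By the law of total covariance,
$$\mathrm{Cov}(\phi,1_{J^+}\mid J)=\mathrm E[\mathrm{Cov}(\phi,1_{J^+}\mid\mathcal G)\mid J]+\mathrm{Cov}\big(\mathrm E[\phi\mid\mathcal G],\mathrm E[1_{J^+}\mid\mathcal G]\,\big|\,J\big).$$
The last term is nonnegative by the second claim and (F2). ∎

**Lemma 2** (Discretization). *Let $(X_a,X_S)$ be MTP₂ with continuous marginals, and let $Y=1\{X_a\le y\}$. Let $\mathcal G$ be a grid for $X_S$ whose intervals have marginal probability at most $h$. Then*
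$$\mathrm E\big|\mathrm E[Y\mid X_S]-\mathrm E[Y\mid\mathcal G]\big|\le|S|h .$$

*Proof.* Work with the increasing function $\phi=1-Y$. In round $\ell=0,1,\dots$, cut every interval of positive probability into two parts of equal probability, one interval at a time. By Lemma 1, cutting $J$ changes the conditional expectation in $L^1$ by at most
$$\tfrac12\,\mathrm P(J)\,\{\mathrm E[\phi\mid J^+]-\mathrm E[\phi\mid J^-]\}.$$
In round $\ell$, we have $\mathrm P(J)\le h2^{-\ell}$. On each axis the differences in braces sum to at most one, by the monotonicity in Lemma 1. The total over all rounds is thus at most $|S|h$.

The refined grids determine each $F_j(X_j)$, and hence $X_S$, almost surely. The martingale convergence theorem completes the proof. ∎

**Lemma 3** (Odds Ratio Budget). *Let $(p_{ij})$ be a nonnegative $r\times r'$ array satisfying (1), with $p_{1r'}p_{r1}>0$. Consider disjoint rectangles of consecutive rows and columns, each of positive mass. Cut each rectangle once horizontally and once vertically. Let $\nu$ be the covariance of the two upper-side indicators under the array normalized on that rectangle. Then*
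$$\sum\nu\le\log\frac{p_{11}\,p_{rr'}}{p_{1r'}\,p_{r1}}.$$

*Proof.* Delete the zero rows and columns. We first show that all remaining entries are positive. The support is closed under $\wedge$ and $\vee$. Joining a positive cell of row $i$ with $(1,r')$ shows that $p_{ir'}>0$. Joining a positive cell of column $j$ with $(r,1)$ shows that $p_{rj}>0$. The meet of these two cells is $(i,j)$, so $p_{ij}>0$.

The adjacent log odds ratios are now nonnegative, and their sum telescopes to the right side of the claim. Let $\Omega$ be the sum of those lying inside a given rectangle. For $i<i'$ and $j<j'$ in that rectangle,
$$p_{ij}\,p_{i'j'}\le e^{\Omega}p_{ij'}\,p_{i'j}.$$
Sum over $i,j$ below the cuts and $i',j'$ above them. The normalized quadrant masses then satisfy $q_{--}q_{++}\le e^\Omega q_{-+}q_{+-}$. Hence
$$\nu=q_{--}q_{++}-q_{-+}q_{+-}\le1-e^{-\Omega}\le\Omega .$$
Disjoint rectangles contain disjoint sets of adjacent odds ratios, so the claim follows by summation. ∎

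**Lemma 4** (Ordering). *Suppose that every set $U$ of splits spans at most $k|U|/2$ links of a link graph. Then an admissible ordering of width at most $k$ exists, and it can be found in polynomial time.*

*Proof.* Start with $U$ equal to the set of all splits. Some $I\in U$ has at most $k$ neighbors in $U$. Choose a minimal $I'\in U$ with $I'\subseteq I$. Every neighbor of $I'$ is a neighbor of $I$. Place $I'$ last among the elements of $U$, delete it, and repeat. ∎

**Lemma 5** (Error of a Bisection Model). *Let $p$ be an MTP₂ table, and let $q$ be a bisection model with link graph $\Gamma$ and $M$ parameters. Then*
$$\mathrm{TV}(p,q)\le2W(\Gamma)+\sum_I\sum_{H\in\mathcal H_I}\big|\mathrm P(H\cap I^+)-\pi_{I,H}\mathrm P(H)\big|.$$
*Suppose that $\Gamma$ and the ordering are fixed, and that $\pi_{I,H}=\mathbb P_n(H\cap I^+)/\mathbb P_n(H)$ for a sample of size $n$. Then the double sum is bounded by a variable $\Xi$ with*
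$$\mathrm E\,\Xi\le\sqrt{2DLM/n},\qquad \Pr\big(\Xi>\mathrm E\,\Xi+DL\sqrt{2u/n}\big)\le e^{-u}.$$

*Proof.* Let $\mathcal G_I$ be the partition of $I$ obtained by halving all earlier splits on the other axes. The bisection procedure generates $p$ exactly if it uses the probabilities $\mathrm P(I^+\mid\mathcal G_I)$. Couple this procedure with the one for $q$, optimally at each step while they agree. Summing over the step at which they first differ gives
$$\mathrm{TV}(p,q)\le\sum_I\mathrm E\big[1_I\,|\mathrm P(I^+\mid\mathcal G_I)-\pi_{I,H}|\big],$$
where $H$ is the cell of $\mathcal H_I$ containing the point.

We pass from $\mathcal H_I$ to $\mathcal G_I$ by halving, in order, the earlier splits $J$ on other axes that are not linked to $I$. When such a $J$ is reached, all its ancestors have been halved. None of its descendants has been halved, since they come later than $J$ and are not linked to $I$. So $J$ is an interval of the current grid.

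Apply Lemma 1 at each of these cuts, under $\mathrm P(\cdot\mid I)$ and with $\phi=1_{I^+}$. This gives
$$\mathrm E\big[1_I\,|\mathrm P(I^+\mid\mathcal G_I)-\mathrm P(I^+\mid\mathcal H_I)|\big]\le2\sum_{J\text{ earlier},\ \{I,J\}\notin\Gamma}w_{IJ}.$$
Each omitted pair occurs once in the sum over $I$. The triangle inequality now gives the first claim.

For the second claim, (8) lets us take $\Xi=\sum|\mathbb P_n(A)-\mathrm P(A)|$, summed over the $2M$ sets $A=H\cap I^\pm$. Every point lies in exactly $DL$ of these sets. Hence
$$\mathrm E\,\Xi\le\sum\sqrt{\mathrm P(A)/n}\le\sqrt{2DLM/n}.$$
Changing one observation changes $\Xi$ by at most $2DL/n$, so McDiarmid's inequality gives the tail bound. ∎

## Appendix C. Lower Bounds

We use Assouad's lemma in the following form [19, Section 2.7]. Let $\mathrm P_\lambda$, $\lambda\in\{0,1\}^K$, be laws whose parameters are separated, in a pseudometric, by at least $\gamma$ times the Hamming distance. Suppose that $n\chi^2(\mathrm P_\lambda,\mathrm P_{\lambda'})\le1$ whenever the Hamming distance is one. Then the minimax risk from $n$ observations is at least a universal constant times $K\gamma$.

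For integers $2\le k\le m$, let $B\subseteq[m]^D$ be the union of the diagonal blocks
$$\{(i-1)k+1,\dots,ik\}^D,\qquad 1\le i\le\lfloor m/k\rfloor .$$
Then $|B|\asymp mk^{D-1}$. Let $\langle z_j\rangle\in[k]$ be the position of $z_j$ within its block, and define
$$p_0(z)\propto1_B(z)\exp\Big(10k^{-2}\sum_{i<j}\langle z_i\rangle\langle z_j\rangle\Big).$$
On $B$ we have $p_0\asymp1/|B|$. Within a block, all adjacent log odds ratios equal $10k^{-2}$. Points in different blocks are comparable, so (1) holds with equality for them.

### Proof of Theorem 2, lower bound

Let $v=\min\{k^{-2},\sqrt{|B|/n}\}$. Form $\lfloor|B|/2\rfloor$ disjoint couples of cells in $B$. When $\lambda_i=1$, move mass $cv/|B|$ from one cell of the $i$th couple to the other.

For small $c$, we have $|\log(p_\lambda/p_0)|\le k^{-2}$ on $B$. By (F3) within blocks, every $p_\lambda$ is MTP₂. Neighboring tables have $\chi^2\lesssim c^2v^2/|B|\le c^2/n$. Assouad's lemma gives risk $\gtrsim v$.

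Now take $k=\min\{m,\ 2\vee\lceil(n/m)^{1/(D+3)}\rceil\}$. There are three cases:

- If $n\le m$, then $v\asymp1$.
- If $m<n\le m^{D+4}$, then $v\asymp(m/n)^{2/(D+3)}$.
- If $n>m^{D+4}$, then $v\asymp(m^D/n)^{1/2}$. ∎

### Proof of Theorem 3, lower bound

Let $g(x)\propto\exp(\sum_{i<j}x_ix_j)$ on $[0,1]^D$. Let $\psi$ be a nonzero smooth function with integral zero, supported in the open unit cube. For small $c$, the densities
$$p_\lambda(x)=g(x)+ck^{-2}\sum_{z\in\{0,\dots,k-1\}^D}\lambda_z\,\psi(kx-z)$$
are uniformly close to $g$ in $C^2$. Hence $\partial_i\partial_j\log p_\lambda\ge1/2$ for $i\ne j$, and $p_\lambda\in\mathcal D(\beta,R)$. Neighbors have $\chi^2\lesssim k^{-4-D}$ and total variation distance $\asymp k^{-2-D}$. Assouad's lemma with $k\asymp n^{1/(D+4)}$ gives risk $\gtrsim n^{-2/(D+4)}$.

For the other term, use $1+ck^{-\beta}\sum_{z=0}^{k-1}\lambda_z\psi(kx_1-z)$ with a univariate $\psi$. These are product densities, and so are MTP₂. Taking $k\asymp n^{1/(2\beta+1)}$ gives risk $\gtrsim n^{-\beta/(2\beta+1)}$. ∎

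The remaining bounds add binary responses to the block design. Take $m=k^2$, so that $|B|=k^{D+1}$. For $\lambda\in[0,1]^B$, put
$$f_\lambda(z)=\frac14+\frac{z_1+\dots+z_D+\lambda_z/2}{4Dk^2}\in\Big[\frac14,\frac34\Big].$$

**Lemma 6** (Adding Responses). *For $f\in[1/4,3/4]$, let $h(\cdot,f)$ be a positive mass function on $\{0,1\}^r$. Suppose that $h$ satisfies (1) in $(y,f)$ and that $|\partial_f\log h|\le9$. Suppose also that the odds of each $y_i$ given the others increase strictly in $f$. Then the law $p_0(z)h(y,f_\lambda(z))$ of $(Y,Z)$ is MTP₂. Each coordinate of $Z$ is adjacent to all other coordinates in its conditional independence graph.*

*Proof.* The function $f_\lambda$ is strictly increasing on $B$, and it changes by at most $3/(8k^2)$ in a unit step. So the factor $h$ changes an adjacent log odds ratio between two coordinates of $Z$ by at most $27/(4k^2)<10/k^2$. Within a block, every adjacent log odds ratio involving a coordinate of $Z$ is therefore strictly positive. This proves the claim about the graph.

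The remaining log odds ratios are nonnegative, so (F3) gives (1) within a block. For $z\le z'$ in different blocks, (1) reduces to the same inequality for $h$ at $f_\lambda(z)\le f_\lambda(z')$. ∎

To obtain continuous laws, add an independent uniform $(0,1)$ variable to each coordinate of $(Y,Z)$, and append independent uniform coordinates up to dimension $d$. The resulting density is piecewise constant and satisfies (1), and the edges are unchanged.

For $r\le2$, only the edge between the two responses can be missing among the first $r+D$ coordinates. The local Markov property therefore holds, and the law belongs to $\mathcal P_{d,r+D-1}$.

### Proof of Theorem 4, lower bound

*Step 1. (The nonparametric term.)* Apply Lemma 6 with $D=s$, $r=1$, $h(y,f)=f^y(1-f)^{1-y}$ and $\lambda\in\{0,1\}^B$. The law of $X_{-1}$ does not depend on $\lambda$. The marginal density of $X_1$ is at least $1/4$ on its support $[0,2]$.

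Clip $\hat Q_1$ to $[0,2]$, which does not change the loss. The loss is then at least one quarter of the $L^1$ distance between $\hat Q_1$ and $Q_1$ in $(\tau,X_{-1})$. The distance between the quantile functions for $\lambda$ and $\lambda'$ is at least that between the conditional means, which is $\sum_zp_0(z)|f_\lambda(z)-f_{\lambda'}(z)|$.

Thus we may take $\gamma\asymp k^{-2}/|B|$. Neighbors have $\chi^2\lesssim k^{-4}/|B|=k^{-(s+5)}$. Choose $k$ to be a large multiple of $n^{1/(s+5)}$. Assouad's lemma gives risk $\gtrsim k^{-2}\asymp n^{-2/(s+5)}$.

*Step 2. (The dimension term.)* Let $\mathrm P_0$ be uniform on $[0,1]^d$. For $b=2,\dots,d$ and $0<\omega\le1/2$, let $\mathrm P_b$ have density
$$1+\omega(2x_1-1)(2x_b-1).$$
The mixed derivative of its logarithm in $(x_1,x_b)$ is positive. Hence $\mathrm P_b\in\mathcal P_{d,s}$, and its only edge is $\{1,b\}$.

Under all these laws, $X_1$ and $X_{-1}$ are each uniform, so the loss is one fixed pseudometric. Under $\mathrm P_b$, we have $\mathrm E[X_1\mid X_{-1}]=\frac12+\frac\omega6(2X_b-1)$. The quantile functions under $\mathrm P_b$ and $\mathrm P_0$ are therefore at distance $\theta_{1b}\ge\omega/12$.

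The perturbations for different $b$ are orthogonal under $\mathrm P_0$. If $n\omega^2\le\log d$, then
$$\chi^2\Big(\frac1{d-1}\sum_b\mathrm P_b^n,\ \mathrm P_0^n\Big)=\frac{(1+\omega^2/9)^n-1}{d-1}\le\frac{d^{1/9}-1}{d-1}\le\frac19. \tag{9}$$
The total variation distance between these two laws is then at most $1/6$.

Consider the test that asks whether $\hat Q_1$ is within $\omega/24$ of its value under $\mathrm P_0$. By (9), its two error probabilities sum to at least $5/6$. So under one of the laws, the loss is at least $\omega/24$ with probability at least $5/12$. Take $\omega=\min\{1/2,\sqrt{\log d/n}\}$. ∎

### Proof of Corollary 1(ii)

Take $\omega=12\theta$ in the last construction. Under (5), the event $\{\hat E^I=\emptyset\}$ has probability at least $3/4$ under $\mathrm P_0$ and at most $1/4$ under each $\mathrm P_b$. By (9), this forces $n>\log d/(144\theta^2)$. For $s=1$, this proves the claim.

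For $s\ge2$, apply Lemma 6 with $D=s-1$ and $r=2$. Under $\mathrm P_\lambda$, let $Y_1$ and $Y_2$ be independent Bernoulli$(f_\lambda(Z))$ variables given $Z$. Then $\{1,2\}\notin E^I$.

Let $\bar{\mathrm P}$ be the average of $\mathrm P_\lambda$ over uniform $\lambda\in\{0,1\}^B$. It has the form in Lemma 6, with $\lambda\equiv1/2$ and
$$h(y,f)=f^{y_1+y_2}(1-f)^{2-y_1-y_2}+(-1)^{y_1+y_2}\sigma^2,\qquad\sigma=(16Dk^2)^{-1}.$$
The responses have conditional covariance $\sigma^2>0$. We have $|\partial_f\log h|\le8+O(\sigma^2)$, and the conditional log odds have derivative $1/\{f(1-f)\}+O(\sigma^2)$ in $f$. So the hypotheses of Lemma 6 hold for large $k$, and $\bar{\mathrm P}\in\mathcal P_{d,s}$. As in Step 1 of the preceding proof, under $\bar{\mathrm P}$,
$$\theta_{12}\ge\tfrac14\,\mathrm E\big|\mathrm E[Y_1\mid Y_2,Z]-\mathrm E[Y_1\mid Z]\big|=\sigma^2/2 .$$
Choose the largest $k$ with $\sigma^2/2\ge\theta$, so that $k\asymp\theta^{-1/4}$.

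The values of $Z$ have the same law under $\bar{\mathrm P}^n$ and under the average of the $\mathrm P_\lambda^n$. When these values are distinct, the responses also have the same conditional law. The total variation distance is therefore at most
$$n^2\max_zp_0(z)\lesssim n^2k^{-s}.$$
By (5), it must be at least $1/2$. Hence $n\gtrsim k^{s/2}\asymp\theta^{-s/8}$. ∎
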